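# Online Steiner Forest with Constant Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that maintains an $O(1)$-approximate Steiner forest under arrivals of terminal pairs with $O(1)$ amortized edge changes per arrival. The best previous bound was $O(\log n)$. We also show that the stronger guarantees known for Steiner trees fail for forests. If pairs may also depart, or if the bound must hold for each individual arrival, then a constant competitive ratio requires polynomial recourse, even on the line. These results answer a question of Gupta and Kumar.

## 1. Introduction

Pairs of terminals $\{v,\bar v\}$ arrive one at a time in a metric space with distance $d$. Terminals of different pairs may share a location, and $d(v,\bar v)>0$. An algorithm maintains a set $F$ of edges between terminals that connects every pair. Write $|e|$ for the length of an edge, $w(F)$ for total length, and $\mathrm{OPT}$ for the current optimum. The algorithm is *$c$-competitive* if $w(F)\le c\cdot\mathrm{OPT}$ at all times. Its *recourse* is the number of edge insertions and deletions. By doubling and shortcutting, the optimum for any subset of the pairs, using only their terminals, is at most $2\,\mathrm{OPT}$.

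### Previous results

If edges cannot be deleted, the optimal ratio for $n$ pairs is $\Theta(\log n)$ [IW, BC].

For Steiner *trees*, a constant ratio is achievable with constant recourse in three settings:

- amortized under arrivals (Megow, Skutella, Verschae and Wiese [MSVW]);
- worst-case under arrivals (Gu, Gupta and Kumar [GGK]);
- amortized under arrivals and departures (Gupta and Kumar [GK]).

Gupta and Kumar asked for similar results for Steiner forest, "even in the amortized setting, even for insertions only" [GK, §6].

The best result so far is due to Long, Mahabadi, Sarkar and Tarnawski [LMST]. For arrivals only, and any $1\le\lambda\le\log n$, they obtain ratio $O((\log n)/\lambda)$ with amortized recourse $O(\lambda)$. In particular, their constant-competitive algorithm has recourse $O(\log n)$.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1]$ there is a deterministic polynomial-time $O(\log(2/\varepsilon))$-competitive algorithm for online Steiner forest with the following guarantee. For every $t$, it deletes at most $\varepsilon t$ edges and inserts at most $(2+\varepsilon)t$ edges during the first $t$ arrivals.

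Taking $\varepsilon=1$ gives a constant ratio with constant amortized recourse. The dependence on $\varepsilon$ is optimal (Section 4).

**Theorem 2.** Let $c,R$ be positive integers and let $L=2^{24c}-1$. Consider a possibly randomized algorithm for terminals in $[0,1]$ that is $c$-competitive in expectation on all sequences of at most $n$ updates. Suppose that either

(a) it handles arrivals and makes at most $R$ expected edge changes at each arrival; or

(b) it handles arrivals and departures and makes at most $Rm$ expected edge changes on each sequence of $m\le n$ updates.

Then $R>n^{1/L}/(160L(L+1))$. This holds even if edges may end at arbitrary points of $[0,1]$.

In both settings, polylogarithmic recourse therefore forces ratio $\Omega(\log\log n)$. Conversely, an arbitrarily small polynomial suffices in setting (b). In the next theorem, as in [GK], departed terminals may serve as intermediate vertices.

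**Theorem 3.** For every integer $h\ge1$, sequences of $n$ arrivals and departures can be served with ratio $O(h)$ and amortized recourse $O(hn^{1/h})$.

### Approach

Our approach resembles the one that Eppstein and Khodabandeh [EK] used to maintain light spanners. They define a distance in which travel through lower-level structure is discounted. They enforce lightness by forbidding this distance to be too small for the pairs they connect, repair violations one at a time, and pay for the repairs with a potential. We use none of their theorems.

For Steiner forest, the obstacle identified in [LMST] is that one long connection may pass through many small components. Revoking it then changes many edges. We avoid this by maintaining a partition of the terminals whose parts *only merge*. When a discounted distance within a part becomes too small, the part absorbs one carefully chosen part on the offending route. A potential argument shows that all these merges remain affordable, whatever arrives later. Single-edge swaps then maintain the forest itself.

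## 2. Territories

Fix a set of pairs. We use the timed moat-growing process of Könemann, Leonardi, Schäfer and van Zwam [KLSZ], a variant of [AKR, GW].

Each terminal $v$ has a lifetime $\rho(v)=d(v,\bar v)/2$ and a load $\ell(v)$, initially zero. An edge $uv$ is *tight* if $\ell(u)+\ell(v)\ge d(u,v)$. The *moats* at time $\tau\ge0$ are the components of the graph of tight edges. A moat is *active* if it contains a terminal $v$ with $\rho(v)>\tau$. All loads in active moats grow at unit rate.

Whenever moats merge, including at time zero, add tight edges to a forest $T$ so that each moat spans a subtree of $T$. For every edge $uv$,

$$\int_0^\infty \#\{\text{active moats at time }\tau\text{ containing exactly one of }u,v\}\,d\tau\le d(u,v),\tag{1}$$

with equality if $uv\in T$. Indeed, the integral is the value of $\ell(u)+\ell(v)$ when $u$ and $v$ first share a moat, or its final value if they never do.

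Let $\theta(v)$ be the first time at which the moat of $v$ is inactive. Call that moat the **territory** $M(v)$ of $v$. The **class** of a territory $M$ is $K(M)=\{v:M(v)=M\}$.

**Lemma 4.**

(a) Any two territories are nested or disjoint. If $u\in M(v)$, then $M(u)\subseteq M(v)$.

(b) Every pair lies within one class.

(c) When pairs are added to the instance, each $M(v)$ can only grow, and terminals in a common class remain in a common class.

*Proof.* (a) Moats only merge, and $u\in M(v)$ implies $\theta(u)\le\theta(v)$.

(b) The loads of $v$ and $\bar v$ both grow until time $\rho(v)$. From then on they share a moat.

(c) Run the process on both instances. Divide time into finitely many intervals on which neither run changes its moats or their activity. Suppose that, at the start of an interval, every old terminal has at least as much load in the new run as in the old. Then each old moat lies in a new moat, which is active if the old one is. So the inequality between loads persists through the interval.

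By induction these relations always hold. Hence $\theta(v)$ and $M(v)$ can only grow. Two terminals in a common old class thus lie in each other's new territories, which are equal by (a). ∎

A set $G$ is **anchored** if $G\subseteq M(a)$ for some $a\in G$. We call $a$ an *anchor* and put $M(G)=M(a)$. By Lemma 4(a), this does not depend on the anchor, and $M(v)\subseteq M(G)$ for all $v\in G$. If two anchored sets have intersecting territories, then their union is anchored and has the larger of the two territories.

**Lemma 5.** There is a subforest $H_0\subseteq T$ such that:

1. $w(H_0)\le6\,\mathrm{OPT}$;
2. each class $K(M)$ lies in one component of the induced graph $H_0[M]$;
3. each component $G$ of $H_0$ is anchored, and $\sum_G\operatorname{diam}M(G)\le w(H_0)$.

*Proof.* For each territory $M$, choose two *diameter points* realizing $\operatorname{diam}M$. Let $T_M$ be the minimal subtree of $T$ containing these points and $K(M)$. It lies within $M$, and its vertex set is anchored with territory $M$. Let $H_0=\bigcup_M T_M$.

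Property 2 is immediate. Each component $G$ is a connected union of trees $T_M$, so it is anchored and contains $T_{M(G)}$. This gives property 3.

For property 1, let $N(\tau)$ be the number of active moats. Fix an optimal forest. By (1), the active moats crossed by its edges contribute at most $\mathrm{OPT}$ to $\int N$. Any other active moat at time $\tau$ contains a whole optimal tree $Z$ having a terminal of lifetime greater than $\tau$, so $\tau<w(Z)/2$. Each tree lies in at most one moat at a time. Therefore $\int N\le\frac32\mathrm{OPT}$.

Now contract the moats at time $\tau$ and discard loops. The graph $H_0$ remains a forest. Suppose an inactive moat $S$ is a leaf, and its incident edge belongs to $T_M$. Then $M\supsetneq S$, so the terminals in $K(M)$ have $\theta>\tau$ and lie outside $S$. As $T_M$ has a leaf in $S$, that leaf is a diameter point of $M$.

At most $N(\tau)$ territories have a class member with $\theta>\tau$. This is because such terminals lie in active moats, and two of them in the same moat have the same territory. There are consequently at most $2N(\tau)$ inactive leaves.

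In a forest, the sum of $\deg-2$ over non-isolated vertices is nonpositive. So the active moats have total degree at most $4N(\tau)$. Equality in (1) now gives $w(H_0)\le4\int N\le6\,\mathrm{OPT}$. ∎

## 3. A partition whose parts only merge

Write $\operatorname{mst}(C)$ for the length of a minimum spanning tree on $C$, using no other vertices.

**Theorem 6.** Under arrivals, one can maintain in polynomial time a partition $\Pi$ of the terminals such that every pair lies within a part, parts never split, and at all times

$$\sum_{C\in\Pi}\operatorname{mst}(C)\le144\,\mathrm{OPT}.$$

### 3.1 The algorithm

All parts will be anchored, and each class will lie within a part. In particular, distinct parts have distinct territories.

A *shortcut* for a part $C$ is a territory $M(C')\subseteq M(C)$ of another part $C'$. For $x,y\in C$, define the discounted distance

$$\delta_C(x,y)=\min\sum_{i=0}^{m}d(X_i,X_{i+1}).$$

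The minimum is over $m\ge0$ and shortcuts $X_1,\dots,X_m$ for $C$, with $X_0=\{x\}$ and $X_{m+1}=\{y\}$. The distance between two sets is that of their closest points. We maintain the invariant

$$\delta_C(x,y)\ge\tfrac12 d(x,y)\qquad\text{for all }C\in\Pi\text{ and }x,y\in C.\tag{2}$$

When a pair arrives, make it a new part and recompute the territories. Merge parts that meet a common class. Then, while (2) fails, perform the following operation.

**Repair.** Take $C,x,y$ and $X_1,\dots,X_m$ witnessing a violation. Necessarily $m\ge1$. Put $g_i=d(X_i,X_{i+1})$. For $1\le i\le m$, let $v_i$ be an anchor of the part with territory $X_i$, and put $v_{m+1}=y$. Define

$$s_i=d(v_i,y)+2\operatorname{diam}X_i-2\sum_{q=i}^{m}g_q\qquad(1\le i\le m+1).$$

Choose $j$ maximizing $s_j$, and merge the part of $v_j$ into $C$.

This is a genuine merge. We have $s_{m+1}=0$, while $d(v_1,y)\ge d(x,y)-g_0-\operatorname{diam}X_1$ gives

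$$s_1\ge d(x,y)-2\sum_{q=0}^m g_q>0.$$

Thus $j\le m$. Each repair reduces the number of parts, and violations can be found by shortest-path computations. So the running time is polynomial.

Parts stay anchored. Anchors survive arrivals by Lemma 4(c), and we merge only parts whose territories intersect.

For the analysis, record a *certificate* for each repair. Discard the indices below $j$ and renumber so that $j=1$. The repair then joins $v_1$ to $y=v_{m+1}$. From $s_1\ge s_i$ and the triangle inequality,

$$2\,(g_1+\dots+g_{i-1}+\operatorname{diam}X_i)\le d(v_1,v_i)+2\operatorname{diam}X_1\qquad(1<i\le m+1).\tag{3}$$

Also record an anchor $a$ of $C$ from just before the repair. Then

$$v_i\in X_i\subseteq M(v_i)\cap M(a)\qquad(1\le i\le m+1).\tag{4}$$

The recorded sets $X_i$ never change. Since territories only grow, (3) and (4) remain true after all later arrivals.

### 3.2 All past repairs are affordable

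Fix a moment after an arrival has been processed. From now on, territories and $\mathrm{OPT}$ refer to this moment.

**Lemma 7.** There is a graph $H$ on the terminals with $w(H)\le36\,\mathrm{OPT}$ such that each part $C$ lies in one component of $H[M(C)]$.

*Proof.* The *home* of a past repair is the current territory $M(a)$ of its recorded anchor. Start with $H=H_0$. Process all past repairs in order of increasing cardinality of home, breaking ties chronologically. For each, we add edges inside its home, if necessary, to connect $v_1$ to $y$.

The components of $H$ will remain anchored. We pay for the added edges with the potential

$$\Phi=\sum_{G\text{ a component of }H}\operatorname{diam}M(G).$$

Consider a repair with anchor $a$ and home $M=M(a)$. Let $G_0$ be the component of $H$ containing $y$.

*Step 1: $M(G_0)\supseteq M$.* Just before the algorithm made this repair, $a$ and $y$ lay in a common part, which is a subset of $M$. That part had been formed by class merges and earlier repairs. By Lemmas 4 and 5, $H_0$ connects every pair and any two terminals that ever shared a class. The earlier repairs had anchors in the part, so their homes lie within $M$, and they have already been processed. Hence $a\in G_0$, which proves the claim.

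*Step 2: connecting $v_1$ to $G_0$.* If $v_1\in G_0$, add nothing and go to Step 4. Otherwise, let $i$ be the first index with $v_i\in G_0$.

Erase loops from the sequence of components visited by $v_1,\dots,v_{i-1}$, as follows. Put $i_1=1$. Given $i_l<i$, let $G_l$ be the component containing $v_{i_l}$. Let $j_l$ be the last index below $i$ with $v_{j_l}\in G_l$, and put $i_{l+1}=j_l+1$. The process ends with $i_{p+1}=i$, and $G_0,G_1,\dots,G_p$ are distinct. Define

$$\varphi_l=\operatorname{diam}(M(G_l)\cap M),\qquad S=\sum_{l=1}^p\varphi_l,\qquad \Gamma=g_1+\dots+g_{i-1}+\operatorname{diam}X_i.$$

By (4), both $X_{i_l}$ and $X_{j_l}$ lie in $M(G_l)\cap M$. Therefore

$$\operatorname{diam}X_1\le S\qquad\text{and}\qquad d(v_1,v_i)\le S+\Gamma.$$

Substituting into (3) gives $2\Gamma\le3S+\Gamma$, so $\Gamma\le3S$.

Add the edges $v_{i_l}v_{i_{l+1}}$ for $1\le l\le p$. They all lie inside $M$. For $l<p$, the $l$-th edge has length at most $\varphi_l+g_{j_l}+\varphi_{l+1}$. The last has length at most $\varphi_p+g_{j_p}+\operatorname{diam}X_i$. Their total length is thus at most $2S+\Gamma\le5S$.

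*Step 3: the potential drops by at least $S$.* Each $M(G_l)$ meets $M\subseteq M(G_0)$. So the merged component is anchored, and its territory is the largest of $M(G_0),\dots,M(G_p)$. The potential loses the diameters of the other $p$ territories. For every $l\ge1$, both $\operatorname{diam}M(G_l)$ and $\operatorname{diam}M(G_0)$ are at least $\varphi_l$. The loss is therefore at least $S$, whichever territory is largest.

*Step 4: $v_1$ and $y$ are connected inside $M$.* By the processing order, every home processed so far is contained in $M$ or disjoint from it. Contract the maximal such homes, one of which is $M$. They span disjoint subtrees of $T$, and each edge of $H\setminus T$ lies inside one of them. After discarding loops, $H$ is therefore a forest. So a simple path of $H$ cannot leave $M$ and return. Hence $v_1$ and $y$ are connected in $H[M]$.

Summing over all repairs and using Lemma 5,

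$$w(H)\le w(H_0)+5\,\Phi_{\rm initial}\le6\,w(H_0)\le36\,\mathrm{OPT}.$$

Finally, a current part $C$ was formed by class merges and repairs whose territories and homes lie within $M(C)$. Lemma 5(2) and Step 4 show that $C$ is connected in $H[M(C)]$. ∎

### 3.3 Proof of Theorem 6

For a part $C$, let $E_C$ consist of the edges of $H$ that lie inside $M(C)$ but inside no shortcut for $C$. The territories of parts are distinct and pairwise nested or disjoint, so the sets $E_C$ are disjoint.

Take a tree in $H[M(C)]$ containing $C$. Walk around it, using each edge twice, and cut the walk at its visits to $C$. Consider a piece running from $x\in C$ to $y\in C$. Each of its edges outside $E_C$ lies within a shortcut. Its edges in $E_C$ therefore have total length at least $\delta_C(x,y)$, which is at least $d(x,y)/2$ by (2).

Replace every piece by the direct edge between its ends. The result connects $C$ and has length at most $4w(E_C)$. Thus

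$$\sum_C\operatorname{mst}(C)\le4w(H)\le144\,\mathrm{OPT}.\qquad∎$$

## 4. Maintaining the forest: proof of Theorem 1

This section combines factor-two swaps [IW] with the idea of leaving short edges alone [MSVW]. Charging a connection to the extent of a component that it joins is related to the width potential of [G+].

Let $\Pi_t$ be the partition after arrival $t$, and put $W_t=\sum_{C\in\Pi_t}\operatorname{mst}(C)$. Let $B_t$ be the least power of two, with any integer exponent, that is at least $\max_{s\le t}W_s$. Every earlier optimum is at most twice the current one, so $B_t=O(\mathrm{OPT})$.

Let $\sigma_t(v)$ be the diameter of the part containing $v$. Define a graph $\mathcal G_t$ on the terminals by

$$uv\in\mathcal G_t\iff d(u,v)\le\min\{\sigma_t(u),\sigma_t(v)\}.$$

This graph only gains edges, and each part is a clique in it. Every spanning forest of $\mathcal G_t$, meaning a forest with the same components, is therefore feasible.

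Moreover, $\mathcal G_t$ has a spanning forest of length at most $2W_t$. To see this, extend the minimum spanning trees of the parts to a spanning forest. The extra edges form a forest on the parts. Root it and charge each edge to its child part $C$. That edge has length at most $\operatorname{diam}C\le\operatorname{mst}(C)$.

**Algorithm.** Put $\eta=\varepsilon/12$. Maintain a spanning forest $F$ of $\mathcal G_t$, each of whose edges occupies a labelled *slot*. Let $m_B$ be the current number of slots with label $B$. An edge in such a slot is *short* if its length is at most $B/(\eta m_B)$. After arrival $t$:

1. **Grow.** Scan the edges of $\mathcal G_t$ in nondecreasing order of length. Insert each edge that joins two components of $F$, giving it a new slot with label $B_t$.
2. **Swap.** While some non-short $e\in F$ and some $f\in\mathcal G_t$ with $|f|\le|e|/2$ make $F-e+f$ a spanning forest, replace $e$ by $f$ in the same slot.

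There are fewer than $2t$ slots after $t$ arrivals.

**Lemma 8.** Among the slots with label $B$, the $j$-th largest initial edge length is at most $3B/j$.

*Proof.* Fix $r>0$, and let $t$ be the latest arrival so far with $B_t=B$. Each part $C\in\Pi_t$ of diameter greater than $r$ has a tour of length at most $2\operatorname{mst}(C)$. Cutting this tour partitions $C$ into at most $2\operatorname{mst}(C)/r+1\le3\operatorname{mst}(C)/r$ cells of diameter at most $r$. There are at most $3B/r$ cells in total.

Consider all edges longer than $r$ inserted by Grow up to arrival $t$. Each joins two distinct cells. We claim that they form a forest on the cells.

Otherwise, take a cycle, and let $e$ be its last inserted edge, inserted at arrival $s$. All endpoints of edges on the cycle have $\sigma_s>r$. Two distinct such endpoints in one cell are therefore adjacent in $\mathcal G_s$ by an edge shorter than $e$. They were connected in $F$ before $e$ was scanned. The ends of every other cycle edge were also connected, because swaps preserve components. So the ends of $e$ were already connected, a contradiction.

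Thus at most $3B/r$ of the initial lengths exceed $r$. This holds for every $r>0$, which proves the lemma. ∎

**Cost.** Lengths in a slot only decrease. Writing $m=m_B$, the short edges with label $B$ have total length at most

$$\sum_{j=1}^{m}\min\Big\{\frac{3B}{j},\frac{B}{\eta m}\Big\}\le3B\int_0^m\min\Big\{\frac1x,\frac1{\eta m}\Big\}\,dx=3B\Big(1+\ln\frac1\eta\Big).$$

The distinct labels sum to at most $2B_t$.

Let $F^*$ be a minimum spanning forest of $\mathcal G_t$. By bijective basis exchange [B], there is a bijection $\pi:F\to F^*$ such that each $F-e+\pi(e)$ is a spanning forest. Since no swap applies, every non-short edge satisfies $|e|<2|\pi(e)|$. Hence

$$w(F)\le4W_t+6B_t\Big(1+\ln\frac1\eta\Big)=O(\log(2/\varepsilon))\cdot\mathrm{OPT}.$$

**Recourse.** Fix a label $B$ that currently has $m$ slots. Every edge ever removed from them was longer than $B/(\eta m)$. Order the slots as in Lemma 8. If the $j$-th slot has undergone at least $i+1$ swaps, then

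$$\frac{3B}{j\,2^i}>\frac{B}{\eta m},\qquad\text{so}\qquad j<\frac{3\eta m}{2^i}.$$

Summing over $i\ge0$ bounds the swaps for this label by $6\eta m$. Over all labels there are at most $12\eta t=\varepsilon t$ swaps. These are the only deletions, and Grow makes fewer than $2t$ insertions. This proves Theorem 1. ∎

**Optimality in $\varepsilon$.** The usual dyadic instance gives a matching bound for deterministic algorithms. Present $(0,1)$. Then, in rounds $i=1,\dots,h$, present $(0,x)$ for each odd multiple $x$ of $2^{-i}$ in $(0,1)$. There are $n=2^h$ pairs, and $\mathrm{OPT}=1$.

At the end of round $i$, the solution contains at least $2^{i-2}$ edges inserted in that round, each of length at least $2^{-i}$. If at most $\varepsilon n$ edges are ever deleted, every round with $2^{i-3}\ge\varepsilon n$ contributes at least $1/8$ to the final cost. For $n\ge1/\varepsilon$, there are $\log_2(1/\varepsilon)-O(1)$ such rounds.

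## 5. The lower bound: proof of Theorem 2

On the line, view both pairs and edges as intervals. A feasible solution must cover the union of the demanded intervals, and $\mathrm{OPT}$ equals the Lebesgue measure $\mu$ of that union.

We present random demands from fine scales to coarse scales. Their expected total length is $1$, but their union is small. The union is estimated by percolation on a tree, as in Kakeya-type constructions [BK]. Coarse demands are too few to pay for reorganizing fine edges, so the algorithm cannot exploit the overlap.

### 5.1 The random instance

Let $k=24c$ and $L=2^k-1$, and let $b\ge2$ be an integer. Define scales $r_0,\dots,r_{2L}$ by

$$r_{2j}=(2b)^{j-L},\qquad r_{2j+1}=2r_{2j}.$$

The *level-$i$ cells* are the half-open intervals of length $r_i$ that partition $[0,1)$. For $1\le v\le L$, let $E_v$ be the union of the left halves of the level-$(2v-1)$ cells. Let $\xi_1,\dots,\xi_L$ be independent fair bits.

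Take a complete binary tree of depth $k$. Number its leaves $0,\dots,L$ from left to right. Give the number $v$ to the lowest common ancestor of leaves $v-1$ and $v$.

For a subtree $Q$, define:

- $I_Q$, the intersection of the sets $E_v$ over all $v$ whose left subtree contains $Q$ (an empty intersection is $[0,1)$);
- $A_Q$, the event that $\xi_v=1$ for all $v$ whose right subtree contains $Q$.

For a leaf $j$, put $D_j=I_j$ if $A_j$ occurs, and $D_j=\emptyset$ otherwise. Then $D_j$ is a union of level-$2j$ cells and depends only on $\xi_1,\dots,\xi_j$. *Batch $j$* has one pair for each such cell, namely its two endpoints. It contains at most $1/r_{2j}$ pairs.

For uniform $x\in[0,1)$, the events $x\in E_v$ are independent and have probability $1/2$. Thus $\mathbb E\,\mu(\bigcup_jD_j)$ is the probability $u_k$ that some root-to-leaf path survives when each tree edge is kept independently with probability $1/2$. We have $u_0=1$ and $u_{h+1}=u_h-u_h^2/4$, so $1/u_{h+1}\ge1/u_h+1/4$. For all batches together, therefore,

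$$\mathbb E\,\mathrm{OPT}\le\frac4{k+4}<\frac1{6c}.\tag{5}$$

### 5.2 Slowly changing covers are expensive

**Lemma 9.** Let $F_0,\dots,F_{2L}$ be random finite sets of intervals in $[0,1]$. Suppose that $F_i$ covers $U_i=\bigcup_{2j\le i}D_j$, and that each $\xi_v$ is independent of the tuple $(\xi_1,\dots,\xi_{v-1},F_0,\dots,F_{2v-1})$. Put $\Delta_i=|F_i\mathbin\triangle F_{i-1}|$. Then

$$3\,\mathbb E\,w(F_{2L})+5\sum_{i=1}^{2L}r_{i-1}\,\mathbb E\Delta_i\ge1.$$

*Proof.* Let $S_i=\bigcup_{l\le i}\{e\in F_l:|e|\le r_l\}$. Call a level-$i$ cell *full* if $S_i$ covers it. Call it *owing* if it contains a point of $U_i$ that $S_i$ does not cover. Let $O_i$ be the union of the owing cells, and $C_i$ the union of the full and owing cells. Then $D_j\subseteq C_{2j}$ and $O_{2L}=\emptyset$. We bound

$$Z=\mu(C_0)+\sum_{i=1}^{2L}\mu(C_i\setminus C_{i-1})$$

from both sides.

*Upper bound.* Put $N_i=S_i\setminus S_{i-1}$. Consider a level-$(i-1)$ cell contained in one of the disjoint sets $C_i\setminus C_{i-1}$ and $O_{i-1}$. It is not covered by $S_{i-1}$.

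Suppose it meets no edge of $N_i$. Then the level-$i$ cell containing it is owing. In the first case, that cell lies in $C_i$ but is not full. In the second, it still contains an uncovered demand point. Consequently,

$$\mu(C_i\setminus C_{i-1})+\mu(O_{i-1})\le\mu(O_i)+\sum_{e\in N_i}(|e|+2r_{i-1}).$$

An edge of $N_i$ of length at most $r_{i-1}$ belongs to $F_i\setminus F_{i-1}$. So the last sum is at most $3w(N_i)+2r_{i-1}\Delta_i$. Also $\mu(C_0)\le w(S_0)+\mu(O_0)$. Summing gives

$$Z\le3w(S_{2L})+2\sum_i r_{i-1}\Delta_i.$$

Each edge of $S_{2L}\setminus F_{2L}$ was deleted at some step $i$ for which its length is at most $r_{i-1}$. Hence $Z\le3w(F_{2L})+5\sum_i r_{i-1}\Delta_i$.

*Lower bound.* For a subtree $Q$ with leaves $p,\dots,q$, define

$$Z_Q=\mu(C_{2p}\cap I_Q)+\sum_{i=2p+1}^{2q}\mu\big((C_i\setminus C_{i-1})\cap I_Q\big).$$

We prove by induction that

$$\mathbb E[\mathbf 1_{A_Q}Z_Q]\ge\Pr[A_Q]\,\mu(I_Q).\tag{6}$$

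For a leaf, this follows from $D_j\subseteq C_{2j}$.

Otherwise, let $Q$ have root $v$, left subtree $Q'$ and right subtree $Q''$. Put $z=\mu(C_{2v-1}\cap I_Q)$. Split $Z_Q$ into three contributions.

- Through step $2v-2$, the set $I_Q\cap E_v=I_{Q'}$ contributes $Z_{Q'}$.
- Through step $2v-1$, the set $I_Q\setminus E_v$ contributes at least $\mu((C_{2v-1}\cap I_Q)\setminus E_v)$. This equals $z/2$, because $C_{2v-1}\cap I_Q$ is a union of level-$(2v-1)$ cells.
- Steps $2v,\dots,2q$ contribute at least $\max\{0,Z_{Q''}-z\}$, because $I_{Q''}=I_Q$.

It follows that

$$Z_Q\ge Z_{Q'}+\xi_vZ_{Q''}+(\tfrac12-\xi_v)z.$$

Multiply by $\mathbf 1_{A_Q}$ and take expectations. The last term vanishes, since $\xi_v$ is independent of $(\mathbf 1_{A_Q},z)$. We have $A_{Q'}=A_Q$, $\mu(I_{Q'})=\mu(I_Q)/2$ and $A_{Q''}=A_Q\cap\{\xi_v=1\}$. By induction, each of the other two terms contributes at least $\frac12\Pr[A_Q]\mu(I_Q)$. This proves (6).

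For the whole tree, (6) says $\mathbb EZ\ge1$. ∎

### 5.3 Applying the lemma

Put $R'=2(L+1)R$ and $b=10LR'$. Suppose the theorem fails. Then

$$n\ge(8b)^L\ge2(L+1)(2b)^L.$$

In each setting we extract solutions $F_i$ of the algorithm that satisfy the hypotheses of Lemma 9, with

$$\Delta_{2j-1}=0,\qquad\mathbb E\Delta_{2j}\le R'/r_{2j}\qquad(1\le j\le L).\tag{7}$$

*Setting (a).* Present the batches in order. Let $F_{2j}$ be the solution after batch $j$, and put $F_{2j+1}=F_{2j}$. The hypotheses and (7) are immediate.

*Setting (b).* Define a *level-$j$ episode* recursively:

1. If $j\ge1$, draw a fresh bit $\xi_j$.
2. Insert batch $j$, using the bits of this episode and the enclosing episodes.
3. If $j<L$, run $2b$ level-$(j+1)$ episodes in succession.
4. Delete batch $j$.

The input is one level-0 episode. It contains $(2b)^j$ level-$j$ episodes, and hence at most $2(L+1)(2b)^L$ updates. The algorithm makes at most $R'(2b)^L$ expected changes.

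Independently choose a uniformly random nested chain of episodes $P_0,\dots,P_L$, and apply Lemma 9 to their bits. For $j<L$, let $F_{2j}=F_{2j+1}$ be the solution just before $P_{j+1}$ starts. Let $F_{2L}$ be the solution after the insertions of $P_L$.

When $F_{2j}$ is recorded, exactly the batches of $P_0,\dots,P_j$ are present. The bit of $P_j$ is drawn after $F_{2j-1}$ is determined, which gives the required independence. Finally, $\Delta_{2j}$ is at most the number of changes during $P_j$. As $P_j$ is uniform among the level-$j$ episodes,

$$\mathbb E\Delta_{2j}\le R'(2b)^{L-j}=R'/r_{2j}.$$

In both settings, $r_{2j-1}/r_{2j}=1/b$. Lemma 9 and (7) therefore give

$$3\,\mathbb E\,w(F_{2L})\ge1-5LR'/b=\tfrac12.$$

But competitiveness and (5) give $\mathbb E\,w(F_{2L})<1/6$. This contradiction proves Theorem 2. ∎

## 6. Handling departures: proof of Theorem 3

**Departures only.** Start with $m$ pairs. We maintain an $O(1)$-approximation with $O(m)$ edge changes in total.

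Let $e_1,\dots,e_{2m-1}$ be the edges of a minimum spanning tree of the initial terminals, in nondecreasing order of length. Run a 2-approximation for Steiner forest [AKR] initially and after each departure. Let $A$ be the cheapest solution found so far, and let $B$ be the least power of two that is at least $w(A)$. When no pairs remain, delete all edges.

Initially, and whenever $B$ decreases, rebuild the solution as follows. Keep the longest prefix $e_1,\dots,e_{i-1}$ of total length at most $B$. Add the edges of $A$ that join different components of this prefix. The result is feasible and costs at most $2B\le8\,\mathrm{OPT}$.

The prefix only shrinks, so it accounts for $O(m)$ insertions. If it is the whole tree, nothing else is added. Otherwise every added edge has length at least $|e_i|>0$, so at most $B/|e_i|$ edges are added.

For $q\in\mathbb Z$, let $P_q$ be the total length of the tree edges of length at most $2^q$. The rebuilds with $2^{q-1}<|e_i|\le2^q$ have distinct powers of two $B<P_q$. Together they add at most $4P_q/2^q$ edges. Each tree edge contributes at most $2$ to $\sum_qP_q/2^q$. The total number of insertions, and hence of deletions, is $O(m)$.

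**Arrivals and departures.** We use the standard decomposition into periodically rebuilt groups [BS]. Let $\beta=\lceil n^{1/h}\rceil$. Keep the pairs in groups $0,\dots,h-1$, each served by the algorithm above.

At the $t$-th arrival, let $l\le h-1$ be the largest index such that $\beta^l$ divides $t$. Move the new pair and all pairs of lower groups into group $l$, and restart that group.

Group $l$ has at most $\beta^{l+1}$ pairs and is restarted at most once every $\beta^l$ arrivals. It thus contributes $O(\beta)$ amortized recourse. Each group's solution costs $O(\mathrm{OPT})$, so their union proves Theorem 3. ∎

For ratio $c$ under arrivals and departures, the optimal exponent of $n$ in the recourse thus lies between $2^{-O(c)}$ and $O(1/c)$. Its exact order remains open.
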